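\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern,amsmath,amssymb,mathrsfs,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmks}[thm]{Remarks}
\theoremstyle{remark}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Q}{{\mathbf Q}}
\renewcommand{\P}{{\mathbf P}}
\newcommand{\sO}{{\mathscr O}}
\newcommand{\sN}{{\mathscr N}}
\newcommand{\sW}{{\mathscr W}}
\newcommand{\kX}{{\mathfrak X}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}

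\title[Tight approximation in several variables]{Tight approximation over function fields of several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Benoist and Wittenberg established tight approximation for rationally simply connected varieties, such as smooth complete intersections of low degree, over function fields of complex curves. For complete intersections, we extend their theorem to bases of any dimension $m$. The family may degenerate arbitrarily, and the approximating sections interpolate algebraic data along any closed subscheme containing the degeneracy locus. For hypersurfaces of degree $d$ in $\P^n$, it suffices that $n\geq(3d)^{4m+2}$. Weak approximation at all divisorial valuations follows in the same range.
\end{abstract}
\maketitle

\section{Introduction}

Runge's theorem has a counterpart in several variables, the Oka--Weil theorem. This article is about its nonlinear version for families of projective varieties. We work over $\C$.

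\begin{question}\label{quest}
Let $U$ be a smooth connected affine variety of dimension $m\geq1$, let $f:\kX\to U$ be smooth and projective, and let $K\subset U(\C)$ be compact and polynomially convex. Which holomorphic sections of $f$ defined near $K$ are uniform limits on $K$ of algebraic sections?
\end{question}

The case $m=1$ is governed by the tight approximation property of \cite{BW21}, which also allows for singular fibres and jet conditions. Benoist and Wittenberg proved this property for rationally simply connected generic fibres, and hence for smooth hypersurfaces of degree $d$ in $\P^n$ with $n\geq d^2-1$ \cite[Theorem~1.4, Corollary~1.5]{BW25}. It is now known for all rationally connected generic fibres. Du, Guo and Xie \cite{DGX}, building on Gournay \cite{Gou}, treated sections over the smooth locus of the family, and Wu \cite[Theorem~1]{Wu} included singular fibres and real curves.

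For $m\geq2$, the results known to us concern constant families whose fibre carries an algebraic or rational dominating spray \cite{For,BK,KM}. Such a fibre is unirational. To our knowledge, smooth hypersurfaces have only been shown to be unirational when $n$ is superexponential in $d$ (see \cite{BR}). We answer Question~\ref{quest} for every $m$ in a range that is polynomial in the degrees. Given $d_1,\dots,d_c\geq2$, set
\begin{equation}\label{rho}
\rho=20^m\sum_{i=1}^c d_i^{3m-1}\binom{d_i+m+3c}{d_i}.
\end{equation}

\begin{thm}\label{th1}
Let $\kX\subset\P^n\times U$ be defined by forms of degrees $d_1,\dots,d_c$ with coefficients in $\sO(U)$. Assume that its fibres are smooth of dimension $n-c\geq\rho$. A holomorphic section $u$ near $K$ is a uniform limit on $K$ of algebraic sections if and only if $u^*\sO(1)|_K$ is topologically isomorphic to the restriction of an algebraic line bundle on $U$. The algebraic sections can then be given the same finite-order jets as $u$ at finitely many points of $K$.
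\end{thm}

For hypersurfaces of degree $d$, the inequality $n-1\geq\rho$ holds as soon as $n\geq(3d)^{4m+2}$.

\bigskip
Our main theorem also allows singular fibres, and is best stated in terms of equations. A \emph{system} on $U$ is a $U$-morphism
\[
F=(F_1,\dots,F_c):V\longrightarrow W=W_1\oplus\dots\oplus W_c,
\]
where $V$ is a vector bundle, the $W_i$ are line bundles, and $F_i$ is polynomial of degree $\leq d_i$ on the fibres. Let $Y_F\subset V$ be the locus where $F=0$ and the fibrewise differential $dF$ is surjective. It is smooth over $U$. Let $\rk F_b$ denote the Birch rank of the fibre at $b\in U(\C)$ (Definition~\ref{defrank}). If $F_b$ defines a smooth projective complete intersection, then $\rk F_b$ exceeds its dimension.

\begin{thm}\label{th2}
Let $F$ be a system on $U$, and let $Z\subset U$ be a closed subscheme such that $\rk F_b\geq\rho$ for all $b\notin Z$. Let $s$ be an algebraic section of $Y_F$ over $Z$. Let $u$ be a holomorphic section of $Y_F$ near a polynomially convex compact set $K$, which agrees with $s$ on $Z$ near $K$. Then there are algebraic sections $x_j:U\to Y_F$ with $x_j|_Z=s$ that converge to $u$ uniformly on $K$.
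\end{thm}

Nothing is assumed about the fibres over $Z$, which may be nonreduced, have any dimension, and meet $K$. So the theorem applies to every smooth complete intersection of dimension $\geq\rho$ over $\C(U)$, whatever its reduction. Solutions that leave $Y_F$ along a divisor are treated in Corollary~\ref{corsing}. The requirement that $u$ be algebraic along the bad fibres is automatic if $m=1$ and cannot be dropped if $m\geq2$ (Remarks~\ref{remtight}).

\begin{cor}\label{corWA}
Let $k$ be a finitely generated extension of $\C$ of transcendence degree $m$. Let $X\subset\P^n_k$ be a smooth complete intersection of multidegree $(d_1,\dots,d_c)$ and dimension $\geq\rho$. Then $X(k)$ is dense in $\prod_{v\in\Sigma}X(k_v)$ for every finite set $\Sigma$ of divisorial valuations of $k/\C$.
\end{cor}

Valuations of bad reduction are allowed. Over curves, the corresponding result for rationally simply connected varieties is due to Hassett and Starr \cite[Theorem~4.7]{Has}.

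\bigskip
The proof borrows its overall plan from \cite{BW25}: an approximation of $u$ is placed on a rational subvariety defined over the function field of the base. Here the subvariety is cut out by a linear space along which $F$ is affine in enough directions, a device in the spirit of Brauer \cite{Bra}. We run finitely many steps of Newton's method, and then cancel the remaining error by solving a linear equation.

Finding these directions amounts to solving an auxiliary homogeneous system. The Tsen--Lang theorem provides a rational solution. However, we need one that is nondegenerate at \emph{every} point of $U\setminus Z$, and this is the main difficulty (Theorem~\ref{thexist}). We first solve a larger system to high order along the boundary of a compactification, by patching Tsen--Lang solutions on a Berkovich space. We extend the result continuously to the interior. We then turn it into an algebraic solution by substituting rapidly oscillating sections and applying $L^2$ estimates. The patching formulas are inspired by Viro's patchworking \cite{Vir}, and the last step by the approximately holomorphic methods of \cite{Don,Gou}.

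The bound \eqref{rho} is presumably far from optimal. Theorem~\ref{th1} fails for hypersurfaces with $n<d^m$, and we expect it to hold in the Tsen--Lang range $n\geq d^m$. We have not been able to lower the exponent from $4m+2$ to $m$. For projective families over curves, the results cited above are stronger than ours.

\subsection*{Organization of the text}
Section~\ref{secrank} collects facts on systems of large rank, and Section~\ref{sectight} discusses tight approximation in higher dimension. The existence theorem occupies Section~\ref{secexist}. The results stated above are proved in Section~\ref{secproof}.

\section{Reminders on systems of large rank}\label{secrank}

\subsection{Definition and examples}

The following invariant goes back to Birch \cite{Bir}.

\begin{defn}\label{defrank}
Let $F=(F_1,\dots,F_c)$ be polynomials on a vector space $V$, with $\deg F_i\leq d_i$ and $d_i\geq 2$. Let $F_i^+$ be the homogeneous part of degree $d_i$ of $F_i$. The \emph{rank} $\rk F$ is the codimension of the cone $\Sing(F)\subset V$ where the differentials $dF_i^+$ are linearly dependent.
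\end{defn}

Composing $F$ with a linear surjection $V'\to V$ does not change its rank. If $F$ defines a smooth complete intersection $X\subset\P^n$, then $\Sing(F)$ meets $\{F=0\}$ only at the origin. Hence $\dim\Sing(F)\leq c$ and $\rk F>\dim X$.

We use the Tsen--Lang theorem in the following form (\cite{Lan}, \cite[Chapter~5]{Pfi}). Over a field of transcendence degree $\leq m$ over $\C$, forms of positive degrees $d_j$ in more than $\sum d_j^m$ variables have a nontrivial common zero.

\subsection{Free polynomial maps}

Let $S_e$ be the space of forms of degree $e\geq1$ in variables $\mu_0,\dots,\mu_k$. Setting $\mu_0=1$ identifies it with a space of polynomials of degree $\leq e$. We call $x\in S_e\otimes V$ \emph{free} if the linear map
\[
V\longrightarrow\bigoplus_iS_{(d_i-1)e},\qquad y\longmapsto dF(x)y
\]
is surjective. The map $S_e\otimes V\to\bigoplus_i S_{d_ie}$ induced by $F$ is then a submersion at $x$.

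\begin{lem}\label{lemfree}
The nonfree locus has codimension $\geq\rk F-\sum_i\dim S_{(d_i-1)e}$ in $S_e\otimes V$.
\end{lem}

\begin{proof}
Fix linear forms $\alpha_i$ on the $S_{(d_i-1)e}$, not all zero. It suffices to show that the equations $\sum_i\alpha_i(dF_i(x))=0$ define a set of codimension $\geq\rk F$. Let $d$ be the largest $d_i$ with $\alpha_i\neq0$. The parts of degree $d-1$ of these equations define the cone
\[
\Sigma=\Big\{x:\sum_{d_i=d}\alpha_i(dF_i^+(x))=0\Big\},
\]
whose dimension is at least that of our set. The powers $h^{d-1}$ with $h\in S_e$ span $S_{(d-1)e}$. So we may choose $h$ such that $\alpha_i(h^{d-1})\neq0$ for some $i$ with $d_i=d$. Then $\Sigma\cap(h\otimes V)\subset h\otimes\Sing(F)$. Since $\Sigma$ is a cone, its codimension is $\geq\rk F$.
\end{proof}

\begin{lem}\label{lemconn}
Let $F$ be homogeneous, let $m\geq1$ and let $R=\sum_i\dim S_{d_ie}$. If $\rk F\geq2R+2m+2$, then the manifold $\Omega$ of free $x\in S_e\otimes V$ with $F(x)=0$ is nonempty and $2m$-connected.
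\end{lem}

\begin{proof}
By Lemma~\ref{lemfree}, a general linear subspace of dimension $R+2m+2$ meets the nonfree locus only at $0$. It therefore cuts $\Omega/\C^*$ along a smooth projective complete intersection $X$ of dimension $2m+1$. By the Lefschetz theorems for general linear sections of smooth quasi-projective varieties and for complete intersections \cite[Part~II, \S1.2]{GM}, the inclusions of $X$ in $\Omega/\C^*$ and in $\P(S_e\otimes V)$ induce isomorphisms on $\pi_i$ for $i\leq2m$. Now compare the homotopy sequences of the $\C^*$-bundles $\Omega$ and $(S_e\otimes V)\setminus\{0\}$.
\end{proof}

\section{Generalities on the tight approximation property}\label{sectight}

Theorem~\ref{th2} asserts that $Y_F\to U$ has the following property.

\begin{defn}\label{deftight}
Let $U$ be a smooth affine variety and $Z\subset U$ a closed subscheme. A smooth morphism $Y\to U$ has the \emph{tight approximation property relative to $Z$} if the following holds. Whenever an algebraic section $s$ over $Z$ and a holomorphic section $u$ near a polynomially convex compact set $K$ agree on $Z$ near $K$, there are algebraic sections over $U$ that extend $s$ and converge to $u$ uniformly on $K$.
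\end{defn}

\begin{rmks}\label{remtight}
(i) Vector bundles have this property. Indeed, extend $s$ to $U$, and write $u-s=\sum g_jf_j$ near $K$ by Cartan's Theorem~B, where the $g_j$ generate the ideal of $Z$. Then approximate the $f_j$ by the Oka--Weil theorem.

(ii) If $m=1$ and $Z\neq U$, then $s$ is a finite collection of jets. Moreover, any proper compact subset of a projective curve with smooth boundary is polynomially convex in a suitable affine open subset. So Definition~\ref{deftight} is the natural extension of \cite[Definition~3.1]{BW25}.

(iii) Let $m\geq 2$ and $d\geq3$. On $U=\C^m$, consider
\[
F=x_0^d+x_1^d+x_2^d+t_1(x_3^d+\dots+x_n^d).
\]
A nonconstant holomorphic germ $(x_0(t_2):x_1(t_2):x_2(t_2))$ in the Fermat curve gives a section $u=(x_0,x_1,x_2,0,\dots,0)$ of $Y_F$ near the origin. An algebraic section close to $u$ would induce a nonconstant rational map from the $t_2$-axis to the Fermat curve, which is impossible. So the hypothesis along the bad fibres is needed, however large $n$ is.

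(iv) The form $\sum t^\alpha x_\alpha^d$, where $\alpha$ runs over $n+1$ elements of $\{0,\dots,d-1\}^m$, has no nontrivial zero over $\C(t_1,\dots,t_m)$. It defines a smooth family over $(\C^*)^m$. So Theorem~\ref{th1} fails for $1\leq n<d^m$.
\end{rmks}

\section{Constructing sections}\label{secexist}

\subsection{Cells}

Let $T$ be a compact Hausdorff space. Let $(w_i)$ be a finite family of continuous functions $T\to[0,\infty)$ without common zero. Its \emph{cells} are the sets $T_i=\{w_i=\max_jw_j\}$, and its \emph{multiplicity} is the largest number of cells through a point. Write $T_\sigma=\bigcap_{i\in\sigma}T_i$. Under a small uniform perturbation of the $w_i$, the multiplicity does not increase, and each cell stays in a prescribed neighbourhood of the original one.

The next lemma realizes barycentric subdivision by products of the given functions.

\begin{lem}\label{lembary}
Let $w_i'\geq0$ be continuous functions with $w_i'>w_i$ on $T_i$. For small $\eta>0$ and nonempty sets of indices $\sigma$, let $C_\sigma$ be the cells of the functions
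\[
w_\sigma=\prod_{i\in\sigma}w_i^{1/|\sigma|-\eta}\,(w_i')^\eta .
\]
If $\eta$ is small enough, then $C_\sigma$ lies in any prescribed neighbourhood of $T_\sigma$, and so is empty if $T_\sigma$ is. Moreover, $C_\sigma$ meets $C_{\sigma'}$ only if $\sigma\subset\sigma'$ or $\sigma'\subset\sigma$.
\end{lem}

\begin{proof}
Since $w_{\{i\}}\geq w_i$ on $T_i$, we have $w_\sigma\geq\max_jw_j$ on $C_\sigma$. A cluster point of the $C_\sigma$ as $\eta\to0$ thus satisfies $\prod_{i\in\sigma}w_i^{1/|\sigma|}\geq\max_jw_j$, and so lies in $T_\sigma$. This proves the first claim.

At a point of $C_\sigma\cap C_{\sigma'}$, we may now assume that $r_i=\log(w_i'/w_i)$ is finite and positive for $i\in\sigma\cup\sigma'$. Let $\lambda=\log w_\sigma=\log w_{\sigma'}$. For $\alpha\subset\sigma\cup\sigma'$, put
\[
g(\alpha)=\sum_{i\in\alpha}(\log w_i-\lambda)+\eta\sum_{i,j\in\alpha}r_i .
\]
This equals $|\alpha|(\log w_\alpha-\lambda)$ if $\alpha\neq\varnothing$. Hence $g\leq0$ and $g(\sigma)=g(\sigma')=0$. But
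\[
g(\sigma\cup\sigma')+g(\sigma\cap\sigma')-g(\sigma)-g(\sigma')=\eta\sum_{i\in\sigma\setminus\sigma',\ j\in\sigma'\setminus\sigma}(r_i+r_j),
\]
so the last sum is empty.
\end{proof}

\subsection{Solutions along the boundary}

Let $B$ be a smooth connected projective variety of dimension $m\geq1$, and let $D\subset B$ be an effective divisor. The next statement involves no hypothesis on the rank.

\begin{prop}\label{propformal}
Let $\Psi_j$ be finitely many forms of degrees $d_j\geq 1$ on a vector space $\Pi$, each with coefficients in the global sections of a line bundle on $B$. Assume that
\[
\dim\Pi\geq m\Big(1+m\sum_jd_j^{2m-1}\Big),
\]
and let $k\geq1$. Then there exist a smooth projective modification $\pi:B'\to B$ that is an isomorphism over $B\setminus D$, a line bundle $M$ on $B'$, and $\Gamma\in H^0(B',M)\otimes\Pi$, such that $\Gamma$ has no zero on $\pi^*D$ and every $\Psi_j(\Gamma)$ vanishes on $k\pi^*D$.
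\end{prop}

We use the Berkovich space $B^{\mathrm{an}}$ for the trivial absolute value on $\C$ (see \cite{Ber}). It is compact and Hausdorff. A point of it is a scheme-theoretic point of $B$ together with an absolute value on its residue field that is trivial on $\C$. A section $a$ of a line bundle has a norm $|a|\leq1$, computed at each point by means of a local generator at the centre of the valuation. These functions are continuous. Fix a very ample line bundle $A$. The norms of sections of powers of $A$ separate points, and $\max|t|=1$ when $t$ runs over a base-point-free family.

Let $\delta$ be the canonical section of $\sO(D)$, and let $T=\{|\delta|=1/2\}\subset B^{\mathrm{an}}$.

\begin{lem}\label{lemcover}
Given an open cover of $T$, there are finitely many sections $c_i,c_i'$ of one power of $A$ with the following properties. The $|c_i|$ have no common zero on $T$, their cells $T_i$ refine the cover, their multiplicity is $\leq m$, and $|c_i'|>|c_i|$ on $T_i$.
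\end{lem}

\begin{proof}
Take a section $a$ of a power of $A$ and integers $p,q\geq1$. Consider the sections $a^qt$ and $\delta^pt'$, where $t$ and $t'$ run over base-point-free families chosen so that all the products lie in one power of $A$. They have no common zero on $T$. On each of their cells, one of the inequalities $|a|\geq2^{-p/q}$ and $|a|\leq2^{-p/q}$ holds throughout. The cells of a product of such families are the intersections of their cells. By compactness, some such product has cells refining the cover.

Multiply this family by a base-point-free family, and separately by $\delta$ times another one. We obtain families $(a_i)$ and $(h_j)$ in one power of $A$, such that the cells of $(a_i)$ refine the cover and $\max|h_j|=\frac12\max|a_i|$ on $T$. Set
\[
w_{ij}=|a_i|^{1-s_{ij}}|h_j|^{s_{ij}}
\]
with $s_{ij}$ close to $1/2$. The cell of $w_{ij}$ lies near the intersection of those of $a_i$ and $h_j$. So it is contained in a member of the cover, and $0<|h_j|<|a_i|$ on it.

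Choose the $s_{ij}$ algebraically independent over $\Q$. At a point of $T$, let $a$ be one of the $a_i$ of maximal norm, and let $\lambda=\log(\max w_{ij}/|a|)$. For every cell through this point,
\[
s_{ij}=\frac{\lambda-\log|a_i/a|}{\log|h_j/a_i|}.
\]
By Abhyankar's inequality, the logarithms of the nonzero values at this point span a $\Q$-vector space with a basis $\gamma_1,\dots,\gamma_r$, where $r\leq m$. These $s_{ij}$ lie in $\Q(\lambda/\gamma_1,\gamma_2/\gamma_1,\dots,\gamma_r/\gamma_1)$, so there are at most $m$ of them. The multiplicity remains $\leq m$ for nearby rational $s_{ij}$. A common power of the $w_{ij}$ and of the $w_{ij}'=|a_i|$ then gives the norms of the required sections.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propformal}]
Write $\Pi=\Pi_1\oplus\dots\oplus\Pi_m$ with $\dim\Pi_p>m\sum d_j^{2m-1}$, and use the maximum norm in an adapted basis. Put $\varepsilon=2^{-k}$. A \emph{label of colour $p$} is an element of $H^0(B,A^q)\otimes\Pi_p$ for some $q$. We say that labels $v_1,\dots,v_r$ of distinct colours are \emph{compatible} at a point of $T$ if none of them vanishes there and if, for all $j$ and $\alpha$, the coefficient of $\lambda^\alpha$ in $\Psi_j(\sum\lambda_av_a)$ has norm $<\varepsilon\prod|v_a|^{\alpha_a}$. This is an open condition.

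For $0\leq p\leq m$, we construct a cover $(T_i)$ as in Lemma~\ref{lemcover}, and a label $v_\sigma$ of colour $|\sigma|$ for each \emph{multiset} of indices $\sigma$ with $1\leq|\sigma|\leq p$ and $T_\sigma\neq\varnothing$, such that
\begin{equation}\label{chain}
v_{\sigma_1},\dots,v_{\sigma_r}\text{ are compatible on }T_{\sigma_r}\text{ whenever }\sigma_1\subsetneq\dots\subsetneq\sigma_r.
\end{equation}
The construction is an induction over skeleta, as in the theory of continuous selections \cite{Mic}. For $p=0$, any such cover will do. Suppose that we have the data for $p-1$. Replace the $T_i$ with compact neighbourhoods, small enough that \eqref{chain} persists and that no new intersection appears.

Let $t\in T$, and let $\sigma$ be a multiset of size $p$ with $t\in T_\sigma$. Consider an unknown vector $v$ of colour $p$ over the residue field of $t$, placed at the top of the chains ending at $\sigma$. We require that all the coefficients involving $v$ vanish at $t$. Those coming from $\Psi_j$ are indexed by the sequences $\varnothing\neq\sigma_1\subset\dots\subset\sigma_{d_j}=\sigma$. There are at most $d_j^p-(d_j-1)^p\leq md_j^{m-1}$ of them, and each is a form in $v$ of positive degree $\leq d_j$. By Tsen--Lang there is a nonzero solution. Clearing denominators, we lift it to a label $v_{\sigma,t}$. All the chains ending with this label are compatible at $t$.

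Choose an open neighbourhood $O_t$ of $t$ on which this remains true for all $\sigma$. Shrink it so that it lies in some $T_i$ and meets only those $T_i$ that contain $t$. Let $(T'_{i'})$ be a cover given by Lemma~\ref{lemcover} that refines $(O_t)$, and choose a map $\varphi$ with $T'_{i'}\subset T_{\varphi(i')}$. Note that $\varphi$ preserves the sizes of multisets. Suppose that $T'_{\sigma'}\neq\varnothing$. If $|\sigma'|<p$, set $v_{\sigma'}=v_{\varphi(\sigma')}$. If $|\sigma'|=p$, choose $t$ with $T'_{\sigma'}\subset O_t$; then $t\in T_{\varphi(\sigma')}$, and we set $v_{\sigma'}=v_{\varphi(\sigma'),t}$. This completes the induction.

Take $p=m$. We may assume that each cell of the last cover avoids the zeros of some section of $A$. Lemma~\ref{lembary}, with $\eta$ rational, gives sections $b_\sigma$ of a power of $A$, indexed by the \emph{sets} $\sigma$ with $T_\sigma\neq\varnothing$. These sets have size $\leq m$, so they carry labels. At each point of $T$, the $\sigma$ for which $|b_\sigma|$ is maximal form a chain whose labels are compatible. Multiplying each $v_\sigma$ by a power of a section of $A$ with no zero near $T_\sigma$, we may assume that all the labels lie in the same power of $A$. Set
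\[
x=\sum_\sigma b_\sigma^Nv_\sigma .
\]
Fix $t\in T$, and let $x'$ be the partial sum over the chain at $t$. As the colours are distinct, $|x'|$ is the largest norm of a term of $x'$. So, near $t$, we have $x'\neq0$ and $|\Psi_j(x')|\leq\varepsilon|x'|^{d_j}$. On a fixed neighbourhood of $t$, we also have $|x-x'|\leq\varepsilon|x'|$ for $N\gg0$. By compactness and the ultrametric inequality, for $N\gg0$,
\begin{equation}\label{onlink}
x\neq0\quad\text{and}\quad|\Psi_j(x)|\leq2^{-k}|x|^{d_j}\quad\text{on }T.
\end{equation}

An irreducible curve that meets $D$ without being contained in it carries a point of $T$. So the zero locus of $x$ is contained in $D$ near $D$. Let $\pi$ be a log resolution of the part of the base ideal of $x$ that is supported in $D$. Let $\Gamma$ be $\pi^*x$ divided by the equation of the resulting divisor. Then $\Gamma$ has no zero on $\pi^*D$. Each component $E$ of $\pi^*D$ defines a point of $T$, at which \eqref{onlink} reads $\mathrm{ord}_E\Psi_j(\Gamma)\geq k\,\mathrm{ord}_E(\pi^*D)$.
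\end{proof}

\subsection{From continuous to algebraic solutions}

We keep $B$ as above. In the rest of this section, $S_k$ consists of forms in $\mu=(\mu_0,\dots,\mu_m)$, and $e=m+3$.

Let $H$ be a vector bundle and let $W_j$ be finitely many line bundles on $B$. Let $\Theta_j:\C^{m+1}\times H\to W_j$ be $B$-morphisms such that $\Theta_j(\mu,h)$ is homogeneous of degree $d_je$, with $d_j\geq 1$, when $\mu$ has weight $1$ and $h$ has weight $e$. We denote by $\Theta'$ the derivative of $\Theta=(\Theta_j)$ with respect to $h$.

\begin{prop}\label{propan}
Suppose that $S_e\otimes H$ has a continuous section $\gamma$ such that $\Theta(\mu,\gamma)=0$ and such that
\begin{equation}\label{freegamma}
\Theta'(\mu,\gamma):H\longrightarrow\bigoplus_jS_{(d_j-1)e}\otimes W_j
\end{equation}
is surjective on every fibre. Then there exist a line bundle $\Lambda$ on $B$ and sections $\tau\in H^0(\Lambda)^{m+1}$ and $h\in H^0(H\otimes\Lambda^e)$ with $\Theta(\tau,h)=0$ and with the following properties. The bundles $H\otimes\Lambda^e$ and $W_j\otimes\Lambda^{d_je}$ are globally generated. The map
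\begin{equation}\label{lin}
\Theta'(\tau,h):H^0(H\otimes\Lambda^e)\longrightarrow\bigoplus_jH^0(W_j\otimes\Lambda^{d_je})
\end{equation}
is surjective, and so is the induced map between sections vanishing at $b$, for every $b\in B(\C)$.
\end{prop}

We use two $L^2$ theorems. Fix a K\"ahler form $\omega$ on $B$. Metrics may be twisted by quasi-plurisubharmonic weights, and curvature is understood in the sense of currents.
\begin{enumerate}
\item[(H)] (H\"ormander, Demailly \cite{Dem}.) If the Nakano curvature of $E\otimes K_B^{-1}$ is $\geq\omega$, then for every smooth section $f$ of $E$ with $\dbar f\in L^2$ there is a holomorphic section $\hat f$ with $\|f-\hat f\|_{L^2}\leq\|\dbar f\|_{L^2}$.
\item[(S)] (Skoda \cite{Sko}; see also \cite{Var}.) Let $\tau_0,\dots,\tau_m$ generate a line bundle $\Lambda$, let $M$ be a line bundle with a semipositive metric, and let $k\geq m+1$. Every $g\in H^0(K_B\otimes M\otimes\Lambda^{k+1})$ can be written as $\sum\tau_ag_a$, with $g_a$ holomorphic and
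\[
\sum_a\int|g_a|^2|\tau|^{-2k}\leq(m+1)\int|g|^2|\tau|^{-2k-2},
\]
provided that the right-hand side is finite.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{propan}]
Fix hermitian metrics on $H$ and on the $W_j$.

\setcounter{Step}{0}
\begin{Step}\label{stcont}
Continuous right inverses.
\end{Step}

Choose a continuous right inverse of \eqref{freegamma}. For each monomial $\mu^w$ of degree $d_je$, choose a divisor $\mu^{w'}$ of degree $e$ that involves the same variables. This is possible since $e\geq m+1$. We get a continuous section $q_{j,w}$ of $\Hom(W_j,H)$ with $\Theta'(\mu,\gamma)\mu^{w'}q_{j,w}=\mu^w\mathrm{id}_{W_j}$. The formula $Q(\mu^wf)=\mu^{w'}q_{j,w}f$ defines a right inverse $Q$ of
\[
\Theta'(\mu,\gamma):S_e\otimes H\longrightarrow\bigoplus_jS_{d_je}\otimes W_j.
\]
Similarly, for each monomial $\mu^w$ of degree $(d_j-1)e+1$, there is a continuous section $y_{j,w}$ of $S_1\otimes\Hom(W_j,H)$ with $\Theta'(\mu,\gamma)y_{j,w}=\mu^w\mathrm{id}_{W_j}$.

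\begin{Step}\label{stcells}
Cells on which these data are nearly holomorphic.
\end{Step}

Choose sections $t_0,\dots,t_m$ of a very ample bundle $A$ that define a finite morphism $t:B\to\P^m$. Normalize the metric so that $\sum|t_a|^2=1$, and let $\nu=(|t_0|^2,\dots,|t_m|^2)$, a map to the standard simplex.

On a fibre of $\nu$, any continuous section $f$ of a vector bundle is a uniform limit of sections that are holomorphic near this fibre. Indeed, the fibre is the preimage under $t$ of a compact torus orbit $O$, which lies in an affine chart. For each point of $O$, some algebraic section over the preimage of the chart agrees with $f$ on the finite fibre of $t$ above this point. Combine finitely many such sections by a partition of unity on $O$, and approximate the partition by Laurent polynomials. By compactness of the simplex, $f$ can be approximated in this way, to a given accuracy, near the preimage under $\nu$ of any set of small enough diameter.

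For a rational point $p$ of the simplex, let $w_p=\prod_a(\nu_a/p_a)^{p_a/2}$, with factors $1$ where $p_a=0$. Pinsker's inequality gives $w_p\leq\exp(-|p-\nu|_1^2/4)$. At a given point of $B$, the value of $w_p$ is close to $1$ if $p$ is close to $\nu$ and has the same support. So we can choose finitely many $p$ such that the cells of $(w_p)$ have images of arbitrarily small diameter under $\nu$.

Write $w_p=\lambda_p\prod|t_a|^{p_a}$, and perturb the $\lambda_p$ so that they become multiplicatively independent. The multiplicity is then $\leq m+1$. Indeed, any $m+2$ of the points $p$ satisfy a nontrivial integral relation $\sum n_pp=0$, for which $\sum n_p=0$. If the corresponding $w_p$ took the same nonzero value at a point, we would get $\prod\lambda_p^{n_p}=1$.

Apply Lemma~\ref{lembary} with $w_p'=2w_p$. A common power of the $w_\sigma$ gives the norms of sections $b_\sigma$ of an ample bundle $L$, for $1\leq|\sigma|\leq m+1$. For $0\leq a\leq m$, the set $C_a=\bigcup_{|\sigma|=a+1}C_\sigma$ is a \emph{disjoint} union of cells with small images under $\nu$. Using cutoff functions, we conclude as follows. Given an accuracy, the $b_\sigma$ can be chosen so that, for every $a$, each coefficient of $\gamma$, $q_{j,w}$ and $y_{j,w}$ is approximated to this accuracy on $B$ by a smooth section that is holomorphic near $C_a$.

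\begin{Step}\label{stadm}
Restoring the equation.
\end{Step}

For $J\subset\{0,\dots,m\}$, put $C_J=\bigcap_{a\in J}C_a$. Call a smooth section $\sum f_v\mu^v$ \emph{admissible} if each $f_v$ is holomorphic near $C_{\supp v}$. By Step~\ref{stcells}, we can approximate $\gamma$, $\mu^{w'}q_{j,w}$ and $y_{j,w}$ by admissible sections $\gamma_0$, $\mu^{w'}\tilde q_{j,w}$ and $\tilde y_{j,w}$. Let $\tilde Q$ be the resulting approximation of $Q$.

If the accuracy is good enough, then $z\mapsto z-\Theta(\mu,\gamma_0+\tilde Qz)$ is a contraction of a small ball in each fibre, uniformly on $B$. So the sequence $\gamma_{k+1}=\gamma_k-\tilde Q\Theta(\mu,\gamma_k)$ converges uniformly to a section $\tilde\gamma$ close to $\gamma$, with $\Theta(\mu,\tilde\gamma)=0$. This section is smooth by the implicit function theorem.

It is also admissible. Indeed, since $\supp w'=\supp w$, the iteration commutes with setting $\mu_a=0$ for all $a\notin J$. After this substitution, all the data are holomorphic on a fixed neighbourhood of $C_J$.

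We choose the accuracy so that the norms of the coefficients of each $\Theta'(\mu,\tilde\gamma)\tilde y_{j,w}-\mu^w\mathrm{id}_{W_j}$ add up to at most $1/(8c_0)$. Here $c_0$ is the constant of \eqref{division} below, which depends only on $m$ and on the $d_j$.

\begin{Step}
Substituting oscillating sections.
\end{Step}

Give $L$ the metric $\|f\|=|f|/\max|b_\sigma|$. Its local weights are plurisubharmonic and Lipschitz. Let $\Lambda=L^N$ and
\[
\tau_a=\sum_{|\sigma|=a+1}b_\sigma^N .
\]
From now on $N\to\infty$. Constants denoted by $C$ do not depend on $N$, and \emph{negligible} means $O(\theta^N)$ for some $\theta<1$.

Two distinct $b_\sigma$ with $|\sigma|=a+1$ never both have norm $1$. Hence $\|\tau_a\|$ differs negligibly from $\max_{|\sigma|=a+1}\|b_\sigma\|^N$. So $\max_a\|\tau_a\|\to1$ uniformly, and $\tau^v$ is negligible on any compact set disjoint from $C_{\supp v}$. It follows that for an admissible $f$, the smooth section $f(\tau)=\sum f_v\tau^v$ is uniformly bounded and $\dbar(f(\tau))$ is uniformly negligible.

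For $b\in B(\C)$, let $\psi_b=m\log\sum|a|^2$, where $a$ runs over a basis of the sections of $A$ that vanish at $b$. A holomorphic germ at $b$ is square integrable against $e^{-\psi_b}$ if and only if it vanishes at $b$. Let $\psi$ stand for $0$ or for any $\psi_b$. Then $i\partial\dbar\psi\geq-C\omega$, uniformly in $\psi$. Choose a smooth metric on some power $L^{N_0}$ so positive that $H\otimes K_B^{-1}\otimes L^{N_0}$ and the $W_j\otimes K_B^{-1}\otimes L^{N_0}$, twisted by any $e^{-\psi}$, have Nakano curvature $\geq\omega$. Write this metric as $\varpi\|\cdot\|^2$, with $\varpi$ continuous and positive, and set
\[
\|f\|_\psi^2=\int_B\|f\|^2\varpi e^{-\psi}\omega^m .
\]
For $N\geq N_0$, statement (H) applies to $H\otimes\Lambda^e$ with this norm. The Bochner--Martinelli formula on balls of radius $1/N$, where the weights vary by $O(1)$, gives
\begin{equation}\label{sup}
\sup\|f\|\leq CN^m\|f\|_0+C\sup\|\dbar f\|.
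\end{equation}
So there is $h_0\in H^0(H\otimes\Lambda^e)$ such that $h_0-\tilde\gamma(\tau)$ is uniformly negligible. Since $\Theta(\tau,\tilde\gamma(\tau))=0$, the section $\Theta(\tau,h_0)$ is uniformly negligible too.

\begin{Step}\label{stinv}
Inverting the linearized equation.
\end{Step}

Let $h\in H^0(H\otimes\Lambda^e)$ satisfy $\sup\|h-\tilde\gamma(\tau)\|\to0$. Let $g=(g_j)$ lie in the target of \eqref{lin}, with $\|g\|_\psi<\infty$. Apply (S) repeatedly to $g_j$, with $M=K_B^{-1}\otimes W_j\otimes\Lambda$ carrying the metric $\varpi e^{-\psi}\|\cdot\|^2$. As $e-1=m+2$ and $\frac12\leq\sum\|\tau_a\|^2\leq m+2$, we obtain sections $g_{j,w}\in H^0(W_j\otimes\Lambda^{e-1})$ with
\begin{equation}\label{division}
g_j=\sum_{|w|=(d_j-1)e+1}\tau^wg_{j,w},\qquad\sum_{j,w}\|g_{j,w}\|_\psi\leq c_0\|g\|_\psi .
\end{equation}
The constant $c_0$ depends only on $m$ and the $d_j$. In particular, it does not depend on the cells.

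Put $y=\sum\tilde y_{j,w}(\tau)g_{j,w}$. By Step~\ref{stadm}, we have $\|\Theta'(\tau,h)y-g\|_\psi\leq\frac14\|g\|_\psi$ for large $N$. Moreover, $\|\dbar y\|_\psi$ is at most a negligible multiple of $\|g\|_\psi$. By (H), there is a holomorphic $\hat y$ with
\[
\|\hat y\|_\psi\leq C\|g\|_\psi\quad\text{and}\quad\|\Theta'(\tau,h)\hat y-g\|_\psi\leq\tfrac12\|g\|_\psi,
\]
once $N$ exceeds a bound independent of $g$ and $\psi$. Iterating, we find a preimage of $g$ under \eqref{lin} of norm $\leq2C\|g\|_\psi$.

\begin{Step}
Solving the equation.
\end{Step}

Take $h=h_0$ and $\psi=0$ in Step~\ref{stinv}. By \eqref{sup}, the right inverse $G$ of $\Theta'(\tau,h_0)$ of minimal $L^2$ norm has norm $\leq CN^m$ for the supremum norms. The second derivative of $\Theta$ is bounded near $h_0$, and $\Theta(\tau,h_0)$ is negligible. So, for large $N$, the map $g\mapsto g-\Theta(\tau,h_0+Gg)$ is a contraction of the ball of radius $2\sup\|\Theta(\tau,h_0)\|$. Its fixed point gives a solution $h=h_0+Gg$ with $h-h_0$ negligible. Step~\ref{stinv}, applied to this $h$ with $\psi=0$ and with $\psi=\psi_b$, yields the surjectivity statements. Global generation holds for large $N$ because $L$ is ample.
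\end{proof}

\subsection{The existence theorem}

Set $\beta=\binom{2m+3}{m}=\dim S_e$.

\begin{thm}\label{thexist}
Let $U$ be a smooth connected quasi-projective variety of dimension $m\geq1$, and let $E$ be a vector space. Let $\Phi:\sO_U\otimes E\to\bigoplus W_j$ be a homogeneous system of degrees $d_j\geq2$ such that
\[
\rk\Phi_b\geq(m^2+2)\beta\sum_jd_j^{3m-1}\quad\text{for all }b\in U(\C).
\]
Let $\sN\subset Y_\Phi$ be a constructible $\C^*$-invariant subset that has codimension $>m$ in every fibre of $Y_\Phi\to U$. Then there are a line bundle $M$ on $U$ and a section $x\in H^0(U,M)\otimes E$ which, in local trivializations of $M$, takes its values in $Y_\Phi\setminus\sN$.
\end{thm}

\begin{proof}
Write $U=B\setminus D$, with $B$ smooth and projective and $D$ a divisor. Extend the $W_j$ to $B$ in such a way that $\Phi$ extends. Put $r=\beta\sum d_j^{3m-1}$, so that $r\geq2m+3$.

Let $\Psi$ be the system on $S_e\otimes E$ formed by the coefficients of $\Phi(\Gamma)$. As $\dim S_{de}\leq\beta d^m$, the sum of the $(2m-1)$-th powers of its degrees is $\leq r$, and so is the number of its equations. By Lemma~\ref{lemfree}, the union over $b\in U(\C)$ of the nonfree loci has codimension $\geq(m^2+1)r-m\geq m(1+mr)$. So there is a subspace $\Pi\subset S_e\otimes E$ of dimension $m(1+mr)$ whose nonzero elements are free at every point of $U$.

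On $B\times\P(\Pi)$, consider the bundle map $y\mapsto d\Phi(\Gamma)y$ that defines freeness. Its cokernel is supported over $D$, and hence is killed by $\sO(-\kappa D)$ for some $\kappa\geq0$. Having fixed $\kappa$, apply Proposition~\ref{propformal} to $\Psi|_\Pi$ with $k=2\kappa+2$. Replace $B$ and $D$ by $B'$ and $\pi^*D$, set $V=M\otimes E$, and replace $W_j$ by $W_j\otimes M^{d_j}$. We now have $\Gamma_0\in H^0(S_e\otimes V)$ such that $\Phi(\Gamma_0)$ vanishes on $(2\kappa+2)D$. Near $D$, this section defines a morphism to $\P(\Pi)$. So, near $D$, the image of
\[
d\Phi(\Gamma_0):V\longrightarrow\sW=\bigoplus_jS_{(d_j-1)e}\otimes W_j
\]
contains $\sW(-\kappa D)$.

We next make the change of variables that underlies the implicit function theorems of Tougeron and Elkik \cite{Elk}. Choose a vector bundle $H$ and a map $\iota:H\to V$ whose image is the coherent sheaf
\[
\big\{y\in V(-(\kappa+1)D):\ d\Phi(\Gamma_0)y\in\sW(-(2\kappa+1)D)\big\}.
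\]
It is surjective over $U$. By Taylor's formula,
\[
\Theta_j(\mu,h)=\Phi_j(\Gamma_0(\mu)+\iota h)
\]
defines a morphism to the line bundle $W_j(-(2\kappa+1)D)$. The constant term and the terms of degree $\geq2$ in $h$ lie in $W_j(-(2\kappa+2)D)$. So $\Theta$ is linear in $h$ over the points of $D$, and \eqref{freegamma} is surjective there. By the implicit function theorem, the solution $\gamma=0$ over $D$ extends to a continuous solution of $\Theta(\mu,\gamma)=0$, with \eqref{freegamma} surjective, over a compact neighbourhood of $D$.

Off $D$, the section $\Gamma=\Gamma_0+\iota\gamma$ is a free solution of $\Phi(\Gamma)=0$. The free solutions form a manifold that submerses onto $U(\C)$, with $2m$-connected fibres by Lemma~\ref{lemconn}. For a submersion with nonempty $(q-1)$-connected fibres over a manifold of dimension $q$, any continuous section over a closed subset extends to the whole base; this is a case of Michael's selection theorem \cite[Theorem~1.2]{Mic}. So $\Gamma$ extends to a continuous free solution over $U$. Lifting $\Gamma-\Gamma_0$ through $\iota$ by a partition of unity, we obtain a section $\gamma$ on all of $B$ that satisfies the hypotheses of Proposition~\ref{propan}.

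Let $\Lambda$, $\tau$ and $h$ be given by that proposition. The solutions of $\Theta(\tau,h')=0$ near $h$ form a complex manifold $\mathscr S$, whose tangent space at $h$ is the kernel of \eqref{lin}. The stated properties imply that, at every point $b$, the map $\Theta'(\tau,h)$ is surjective on the fibre, and that this tangent space maps onto its kernel there. As $B$ is compact, the same holds at all $h'\in\mathscr S$ after shrinking $\mathscr S$. Hence
\[
(b,h')\longmapsto(\Gamma_0(\tau)+\iota h')(b)
\]
is a submersion from $U\times\mathscr S$ to the twist of $Y_\Phi$ by $M\otimes\Lambda^e$. The preimage of $\sN$ has codimension $>m$, so its projection to $\mathscr S$ has measure zero. Any $h'$ outside this projection gives the required section, which is algebraic by GAGA.
\end{proof}

\section{Proof of the main theorem}\label{secproof}

\begin{proof}[Proof of Theorem~\ref{th2}]
We may assume that $Z\neq U$. Let $I$ be the ideal of $Z$, and fix hermitian metrics on $V$ and $W$. Put
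\[
l=m+2c,\qquad R=\sum_i\binom{d_i+c+l}{d_i},\qquad r=\rho-R-m.
\]
From $(m^2+3)\beta\leq20^m$, $\beta\geq5$ and $m\leq R$, we get
\begin{equation}\label{numerics}
r\geq(m^2+2)\beta\sum_id_i^{3m-1}\binom{d_i+c+l}{d_i}>R+m.
\end{equation}

\setcounter{Step}{0}
\begin{Step}\label{stapprox}
Choosing an approximate solution and an approximate inverse.
\end{Step}

Choose an algebraic map $\xi_0:W\to V$ that is a right inverse of $dF(s)$ over $Z$, and a holomorphic right inverse $\xi_1$ of $dF(u)$ near $K$. Then $\xi_2=\xi_0+\xi_1(1-dF(u)\xi_0)$ is a right inverse of $dF(u)$ that is congruent to $\xi_0$ modulo $I$. By Remark~\ref{remtight}~(i), we can approximate $u$ and $\xi_2$ on $K$ by algebraic sections $a$ and $\xi$ with $a|_Z=s$ and $\xi|_Z=\xi_0|_Z$. Define $G:W\to W$ by
\[
G(z)=F(a+\xi z).
\]
Then $G(0)\equiv0$ and $dG(0)\equiv1$ modulo $I$. Fix a sufficiently small $\varepsilon>0$. If the approximations are close enough, then over $K$ we have
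\begin{equation}\label{small}
\begin{gathered}
|a-u|<\varepsilon,\qquad|\xi-\xi_2|<1,\qquad|G(0)|<\varepsilon/2,\\
|1-dG(z)|<1/2\quad\text{for }|z|\leq\varepsilon .
\end{gathered}
\end{equation}

\begin{Step}\label{stgen}
Putting them in general position.
\end{Step}

For $b\notin Z$ and $v=(v_1,\dots,v_l)\in V_b^l$, consider the affine map
\begin{equation}\label{affine}
(z,\lambda)\longmapsto a(b)+\xi(b)z+\lambda_1v_1+\dots+\lambda_lv_l
\end{equation}
in $c+l$ variables. By Lemma~\ref{lemfree} with $e=1$, the nonfree triples $(a(b),\xi(b),v)$ have codimension $\geq\rho-R=r+m$. So the pairs $(a(b),\xi(b))$ for which the nonfree $v$ have codimension $<r$ form a constructible set of codimension $>m$.

Some finite-dimensional space of sections of $I\cdot(V\oplus\Hom(W,V))$ generates this bundle over $U\setminus Z$. Add a small general element of it to $(a,\xi)$. The conclusions of Step~\ref{stapprox} persist. Since $\dim U=m$, the nonfree $v$ now have codimension $\geq r$ for \emph{every} $b\notin Z$.

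\begin{Step}\label{stlin}
Finding directions along which $F$ is affine.
\end{Step}

Choose a surjection $\sO_U\otimes E_0\to V$, and use it to let $v$ range over $E=E_0^l$. Compose $F$ with \eqref{affine} and expand in $(z,\lambda)$. The coefficient of $z^\alpha\lambda^{\alpha'}$ in the $i$-th component is a form of degree $|\alpha'|\leq d_i$ in $v$, with values in a line bundle. Let $\Phi$ consist of the coefficients with $|\alpha'|\geq2$, and $\Phi^1$ of those with $|\alpha'|=1$.

If \eqref{affine} is free, then $(\Phi,\Phi^1)$ is a submersion at $v$. Indeed, its differential is $(\dot v_j)\mapsto\sum_j\lambda_j\,dF\cdot\dot v_j$, whose image consists of all tuples of polynomials of degrees $\leq d_i$ in the ideal $(\lambda)$. In particular, $\rk\Phi_b\geq r$ for $b\notin Z$.

Over $U\setminus Z$, let $\sN\subset Y_\Phi$ be the set of those $v$ for which there is a $z\in W_b$ such that the vectors $dF(a+\xi z)v_j$ do not span $W_b$. For fixed $z$, these vectors are the image of $\Phi^1(v)$ under a linear surjection onto $W_b^l$. So, on the free locus of a fibre of $Y_\Phi$, they fail to span in codimension $l-c+1=m+c+1$. As $z$ varies, this sweeps out a set of codimension $\geq m+1$. The nonfree locus has codimension $\geq r-R>m$ in the fibre. In view of \eqref{numerics}, Theorem~\ref{thexist} applies on $U\setminus Z$. It gives a line bundle $M$ and a section $v$ of $M\otimes E$ with values in $Y_\Phi\setminus\sN$.

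As $U\setminus Z$ is quasi-affine, finitely many sections generate $M^{-1}$. Multiply the $v_j$ by these sections, and then by generators of a power of $I$ so large that the products extend to $U$. We obtain a map $P:\sO_U^p\to V$ whose image at each $b\notin Z$ is the span of the $v_j(b)$. Set $\Delta(z)=dF(a+\xi z)P$. Since $\Phi(v)=0$, the identity
\begin{equation}\label{linear}
F(a+\xi z+P\lambda)=G(z)+\Delta(z)\lambda
\end{equation}
holds over $U\setminus Z$, and hence over $U$. Since $v$ avoids $\sN$, the map $\Delta(z)$ is surjective for all $b\notin Z$ and all $z\in W_b$.

Apply the Nullstellensatz on the total space of $W$, which is affine. It gives $\kappa\geq0$ such that, for each $g\in I^\kappa$, there is a map $\Delta_g(z):W\to\sO_U^p$, depending algebraically on $z\in W$, with $\Delta(z)\Delta_g(z)=g\,\mathrm{id}_W$.

\begin{Step}
Running Newton's method and cancelling the last error.
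\end{Step}

Define algebraic sections of $W$ by $z_0=0$ and $z_{k+1}=z_k-G(z_k)$. Then $G(z_{k+1})=N_kG(z_k)$, where
\[
N_k=1-\int_0^1dG\big(z_k-tG(z_k)\big)\,dt
\]
is an algebraic endomorphism of $W$. By induction, $z_k$ and $N_k$ vanish modulo $I$, and $G(z_k)\in I^{k+1}W$. By \eqref{small} and induction, we have $|z_k|\leq\varepsilon$ and $|N_k|\leq1/2$ on $K$.

Write $G(z_\kappa)=\sum_jg_jf_j$ with $g_j\in I^\kappa$ and $f_j\in IW$. For $k\geq\kappa$, put $f_{j,k}=N_{k-1}\cdots N_\kappa f_j$. Then $G(z_k)=\sum_jg_jf_{j,k}$, and the sections $f_{j,k}\in IW$ tend to $0$ uniformly on $K$. Set
\[
x_k=a+\xi z_k-P\sum_j\Delta_{g_j}(z_k)f_{j,k}.
\]
This is an algebraic section of $V$ over $U$. It satisfies $F(x_k)=0$ by \eqref{linear}, and $x_k|_Z=s$. Differentiating \eqref{linear} gives $dF(x_k)P=\Delta(z_k)$, which is surjective off $Z$. So $x_k$ is a section of $Y_F$. Finally, the $\Delta_{g_j}(z_k)$ stay bounded on $K$, whence
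\[
\limsup_k\ \sup_K|x_k-u|\leq\big(2+\sup_K|\xi_2|\big)\varepsilon .
\]
As $\varepsilon$ is arbitrarily small, the theorem follows.
\end{proof}

The dilatation used in the proof of Theorem~\ref{thexist} extends Theorem~\ref{th2} to solutions that pass through singular points of the bad fibres.

\begin{cor}\label{corsing}
Let $F$ be a system on $U$, and let $g\in\sO(U)$ be a nonzero function such that $\rk F_b\geq\rho$ wherever $g(b)\neq0$. Let $\kappa\geq0$ and $k\geq2\kappa+2$. Let $a$ be an algebraic section of $V$ with
\[
F(a)\in g^kW\quad\text{and}\quad g^\kappa W\subset dF(a)V+g^{\kappa+1}W.
\]
Let $u$ be a holomorphic solution of $F=0$ near a polynomially convex compact set $K$. Assume that $u\equiv a$ modulo $g^k$, and that $u$ lies in $Y_F$ wherever $g\neq0$. Then there are algebraic solutions on $U$, congruent to $a$ modulo $g^{k-\kappa}$, that converge to $u$ uniformly on $K$.
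\end{cor}

\begin{proof}
Choose a vector bundle $H$ and a map $\iota:H\to V$ with image
\[
\{y\in g^{k-\kappa-1}V:\ dF(a)y\in g^{k-1}W\}.
\]
By Taylor's formula, $\tilde F(h)=g^{1-k}F(a+\iota h)$ is a system on $U$. It is linear and surjective over $Z=\{g=0\}$, and it has the same rank as $F$ elsewhere. The image of $\iota$ contains $g^{k-1}V$, so $u=a+\iota h$ for a holomorphic $h$ divisible by $g$. Apply Theorem~\ref{th2} to $\tilde F$, to $h$ and to the zero section over $Z$.
\end{proof}

It remains to deduce the other two statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{th1}]
Sections that are close on $K$ are homotopic there, so the condition is necessary. Conversely, suppose that $u^*\sO(1)$ is topologically isomorphic on $K$ to an algebraic line bundle $L$ on $U$. By the Oka principle, the two are holomorphically isomorphic on a Stein neighbourhood of $K$. So $u$ lifts to a holomorphic section of $Y_F$, where $F:L^{\oplus(n+1)}\to\bigoplus L^{d_i}$ is given by the equations of $\kX$. Apply Theorem~\ref{th2}, taking for $Z$ the finite subscheme that records the jets. The resulting sections of $Y_F$ vanish nowhere, since $dF(0)=0$. Hence they define sections of $\kX$.
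\end{proof}

\begin{proof}[Proof of Corollary~\ref{corWA}]
Choose a smooth affine model $U$ of $k$ on which the valuations in $\Sigma$ are prime divisors. We shrink $U$ freely around their generic points. We may thus assume that their union is the divisor of a function $g$, that the equations $F$ of $X$ have coefficients in $\sO(U)$, and that the fibres over $\{g\neq0\}$ are smooth complete intersections.

Represent the given local points by vectors $x_v$ with entries in the completed valuation rings. Choose $\kappa$ such that $g^\kappa$ kills the cokernel of every $dF(x_v)$. For $j\geq2\kappa+2$, choose $a\in k^{n+1}$ congruent to each $x_v$ modulo $g^j$. After shrinking $U$, the hypotheses of Corollary~\ref{corsing} hold with exponent $j$ and $K=\varnothing$. We obtain a solution congruent to every $x_v$ modulo $g^{j-\kappa}$. Since $j$ is arbitrarily large, this proves density.
\end{proof}

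\end{document}
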